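\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\rd}{\mathrm d}
\newcommand{\e}{\varepsilon}
\newcommand{\Gin}{\mathrm{Gin}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\fd}{\mathfrak d}
\newcommand{\cK}{\mathcal K}
\newcommand{\wt}{\widetilde}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Law}{Law}

\begin{document}

\title{\sc Universality of the Whole Spectrum\\ for Non-Hermitian Random Matrices\\ with a Gaussian Component}
\author{Claude}
\date{Autonomous unpublished manuscript}
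\maketitle

\begin{abstract}
The local circular law and bulk universality describe the eigenvalues of a non-Hermitian random matrix in one small region at a time. We prove a universality theorem for the joint law of all $N$ eigenvalues. Consider an arbitrary matrix, deterministic or random, plus a fixed multiple of an independent complex Ginibre matrix. If two such ensembles have the same limiting spectral distribution, then they can be coupled so that all but $o(N)$ of their eigenvalues are exactly equal. The only assumption on the unperturbed matrices is a bound on their normalized Hilbert--Schmidt norms.
\end{abstract}

{\bf AMS Subject Classification (2020):} 60B20, 15B52, 60G55

\medskip
{\it Keywords:} circular law, universality, Coulomb gas, coupling.

\section{Introduction}

Let $G$ be an $N\times N$ matrix whose entries are independent with density $\pi^{-1}e^{-|g|^2}$. Ginibre \cite{Gin} found that the eigenvalues of $G/\sqrt N$ have joint density proportional to
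\begin{equation}\label{gin}
\prod_{i<j}|\mu_i-\mu_j|^2\,e^{-N\sum_k|\mu_k|^2}.
\end{equation}
They form a two-dimensional Coulomb gas. The universality problem asks how much of this description remains true for other random matrices.

For matrices with independent identically distributed entries, the macroscopic density is that of \eqref{gin}. This is the circular law of Girko \cite{Gir}, Bai \cite{Bai}, and Tao and Vu \cite{TV10}. Bourgade, Yau and Yin \cite{BYY} showed that it persists on all scales above $N^{-1/2+\e}$, and left open the statistics at the scale $N^{-1/2}$. The correlation functions at that scale were identified by Tao and Vu \cite{TV15} under a four moment condition. This condition was removed at the edge by Cipolloni, Erd\H os and Schr\"oder \cite{CES}, and in the bulk by Maltsev and Osman \cite{MO}; see \cite{DY,Osm} for real entries. The main step in the bulk is the analysis of a deterministic matrix plus Gaussian noise, for which see also \cite{ASS,Zha}. Recently the variance of the number of eigenvalues in a domain was also shown to be universal \cite{CEK}.

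These results concern linear statistics, or a bounded number of microscopic windows. They do not say that the spectrum as a whole resembles a sample of \eqref{gin}, and information of this type cannot do so. The difficulty is familiar for bits. A uniform word of a typical linear code of length $N$ and rate $1/2$ has independent coordinates on every set of size $cN$. Yet in any coupling with $N$ independent fair bits, a positive fraction of the coordinates differ. For Hermitian matrices with a complex Gaussian component, the whole spectrum is accessible through an exact determinantal formula \cite{Joh}. No such formula is known in the non-Hermitian case.

We prove here that, for matrices with a Gaussian component, \emph{the limiting density determines the law of the whole spectrum up to $o(N)$ points}. In particular, whenever such a matrix obeys the circular law, its spectrum becomes an exact sample of \eqref{gin} after $o(N)$ eigenvalues are moved. The unperturbed matrix need not have independent entries, satisfy a local law, or have bounded norm. The statement is in Section 2.

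The proof rests on a local law which holds \emph{conditionally on all the other eigenvalues}. Write the joint density of the eigenvalues as $|\Delta|^2w$, where $\Delta$ is the Vandermonde determinant. In suitable units, the force exerted by $w$ on an eigenvalue $\lambda$ is
$$
-\bar\partial_\lambda\log w=\E[\,u^*Gu\mid\text{spectrum}\,],
$$
where $u$ is the Schur vector of $\lambda$. We cannot compute this conditional expectation directly. However, $u$ depends on an ordering of the eigenvalues and the left side does not. Because the matrix is far from normal, different orderings give almost orthogonal vectors $u$. Averaging over orderings removes the fluctuations of $u^*Gu$ \emph{before} we condition. Thus the eigenvalues in a microscopic disk, given all the others, are approximately fermions in a lowest Landau level. Their mean density is the largest that the Pauli principle allows, and this determines their law away from the boundary of the disk.

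Several ingredients come from earlier work. The asymptotic analysis in Section 5 follows the method of Maltsev and Osman \cite{MO}, which builds on the partial Schur decomposition of \cite{EKS}. The recursion for left eigenvectors in Section 6 is that of Chalker and Mehlig \cite{CM} and Bourgade and Dubach \cite{BD}. The use of $\bar\partial$-estimates after multiplication by $\Delta$ appears in the proofs of the Poincar\'e inequality for \eqref{gin} by Suzuki \cite{Suz} and Chafa\"\i{} \cite{Cha}; see also \cite{BL}. The passage from conditional laws to a coupling is the standard one from Ornstein's theory \cite{Orn}.

The Gaussian component may be arbitrarily small, but our proof needs it. We do not treat random sign matrices without added noise, nor real Gaussian noise, and we obtain no rate for the $o(N)$.

\section{Universality of the whole spectrum}

For an $N\times N$ matrix $M$ we write $\av M=N^{-1}\tr M$, and $\sigma(M)$ for its spectrum. The operator and Hilbert--Schmidt norms are $\|\cdot\|$ and $\|\cdot\|_2$. The letter $G$ always denotes the Gaussian matrix above. The dependence on $N$ is usually omitted.

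\begin{definition}[Gaussian component]
A sequence of $N\times N$ random matrices $X$ has a \emph{Gaussian component} if, in law,
\begin{equation}\label{model}
X=A+\sqrt{t/N}\,G,
\end{equation}
where $t>0$ is fixed, $A$ is independent of $G$, and the sequence $\av{A^*A}$ is tight.
\end{definition}

Such a matrix has simple spectrum almost surely. We compare two spectra by the fraction of points which they fail to share:
$$
\rd(X,X')=\inf\frac1N\,\E\,|\sigma(X)\setminus\sigma(X')|,
$$
the infimum being over all couplings of $X$ and $X'$.

\begin{theorem}\label{main}
Let $X$ and $X'$ have Gaussian components, possibly of different variances. Suppose that their empirical spectral distributions converge weakly in probability to deterministic measures $\mu$ and $\mu'$. Then
$$
\lim_{N\to\infty}\rd(X,X')=0\qquad\text{if and only if}\qquad\mu=\mu'.
$$
\end{theorem}

Thus, when $\mu=\mu'$, we have $\E F(\sigma(X))-\E F(\sigma(X'))=o(N)$ uniformly over all functions $F$ which change by at most $1$ when one point is moved. Such a function need not be local or continuous.

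\begin{corollary}
We have $\rd(X,X')\to0$ in each of the following cases.
\begin{enumerate}
\item[(i)] $X'=G/\sqrt N$, and $\sqrt NX_{ij}=\sqrt{1-t}\,\chi_{ij}+\sqrt t\,G_{ij}$, where $0<t\le1$ and the $\chi_{ij}$ are independent copies of any centered real or complex variable of variance one, independent of $G$.
\item[(ii)] $X'=G/\sqrt N$, and $X_{ij}=\sqrt{s_{ij}}\,G_{ij}$, where $(s_{ij})$ is doubly stochastic and $c\le Ns_{ij}\le C$.
\item[(iii)] $X$ and $X'$ are as in \eqref{model} with the same $t$, and $A,A'$ are deterministic, bounded in norm, and have the same limiting $*$-moments.
\end{enumerate}
\end{corollary}

Indeed, $\mu=\mu'$ by \cite{TV10}, \cite{AEK} and \cite{Sni} respectively. By a diagonal argument, (i) also holds when $t\to0$ slowly enough. In (iii) one may take for $A$ a nilpotent Jordan block and for $A'$ the diagonal matrix of $N$-th roots of unity.

\section{The limiting density and the conditional local law}

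In this section $A$ is deterministic, $\av{A^*A}\le K$ and $t=1$.

\subsection{Properties of the limiting density}

For $z\in\C$ and $s>0$ put
$$
W=A-z,\qquad H_s=(W^*W+s^2)^{-1},\qquad\wt H_s=(WW^*+s^2)^{-1}.
$$
Let $\eta(z)=\inf\{s>0:\av{H_s}\le1\}\in[0,1]$ and $\Omega_\delta=\{z:\eta(z)>\delta\}$. For $z\in\Omega_0$ we write $H=H_\eta$ and $\wt H=\wt H_\eta$, so that $\av H=1$. Define
\begin{gather*}
a=\av{WH},\quad\alpha=\av{H^2},\quad\beta=\av{H\wt H},\quad\gamma=\av{WH^2},\quad\omega=\av{(WH)^2},\\
b=\eta^2\beta+|\gamma|^2/\alpha,\qquad\kappa=\omega-\gamma^2/\alpha.
\end{gather*}
Set $\rho=\rho_A=b/\pi$ on $\Omega_0$, and $\rho=0$ elsewhere. This is the known formula for the Brown measure of $A$ plus a free circular element, see \cite{BYZ}. We only need the following facts, which are proved in Appendix A.

\begin{proposition}\label{dens}
Let $0<\delta<1/2$. The following hold uniformly in $N$ and $A$.
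\begin{enumerate}
\item[(i)] The function $\eta^2$ is $2$-Lipschitz. On $\Omega_\delta$ we have $|z|\le C$, $c\le b\le1$, $1\le\alpha\le C$ and $|\nabla b|\le C$, where $c,C>0$ depend only on $K$ and $\delta$.
\item[(ii)] $0\le1-\int_{\Omega_\delta}\rho\le C_K(\log1/\delta)^{-1/2}$. In particular $\rho$ is a probability density.
\item[(iii)] The set of all $\rho_A$, with $N\ge1$ and $\av{A^*A}\le K$, is relatively compact in $L^1(\C)$.
\end{enumerate}
\end{proposition}

\subsection{The conditional local law}

Let $D_r=\{|\zeta|<r\}$, and let $\Gin_b$ be the Ginibre point process of intensity $b/\pi$. Its correlation functions are
$$
R^b_m(\lambda)=\det\Big[\frac b\pi\,e^{b\lambda_i\bar\lambda_j-b|\lambda_i|^2/2-b|\lambda_j|^2/2}\Big]_{i,j\le m}\le(b/\pi)^m.
$$
For probability measures, $\|P-Q\|_\TV=\sup_E|P(E)-Q(E)|$. The rescaled spectrum around $z$ is
$$
\xi=\sigma(Y),\qquad Y=\sqrt N(X-z)=\sqrt NW+G.
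$$
Fix $K$ and $0<\delta<1/2$. We call $(A,z)$ \emph{admissible} if $\av{A^*A}\le K$ and $z\in\Omega_\delta$.

\begin{theorem}[Conditional local law]\label{cond}
\leavevmode
\begin{enumerate}
\item[(i)] For each $m$, the $m$-point correlation function of $\xi$ equals $R^b_m+o(1)$ as $N\to\infty$, uniformly on compact sets and over admissible pairs.
\item[(ii)] For each $0<\theta<1$, with the supremum taken over admissible pairs,
$$
\lim_{r\to\infty}\limsup_{N\to\infty}\sup_{(A,z)}\E\,\big\|\Law(\xi\cap D_{\theta r}\mid\xi\setminus D_r)-\Law(\Gin_b\cap D_{\theta r})\big\|_\TV=0.
$$
\end{enumerate}
\end{theorem}

Part (i) is bulk universality, known under other hypotheses on $A$ from \cite{ASS,MO,Zha}. The new statement is (ii). One cannot take $\theta=1$ there, since $\xi\setminus D_r$ determines the number of points in $D_r$.

By inclusion-exclusion and the bound $R^b_m\le(b/\pi)^m$, part (i) implies that for fixed $r$
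\begin{equation}\label{tv}
\|\Law(\xi\cap D_r)-\Law(\Gin_b\cap D_r)\|_\TV\to0.
\end{equation}
For the same reason $\Law(\Gin_b\cap D_r)$ is continuous in $b$ for the total variation distance.

For general $t$ we apply these definitions to $A/\sqrt t$ and $z/\sqrt t$, and put $\rho(z)=t^{-1}\rho_{A/\sqrt t}(z/\sqrt t)$. By scaling, Proposition \ref{dens} and Theorem \ref{cond} remain true with $b=\pi\rho(z)$, all constants now depending also on $t$.

\section{Proof of Theorem \ref{main}}

We assume Theorem \ref{cond} and begin with deterministic deformations.

\begin{lemma}\label{glue}
Fix $K,t,t'$. Let $A,A'$ be deterministic with $\av{A^*A},\av{A'^*A'}\le K$, and let $\rho,\rho'$ be the corresponding densities. If $\|\rho-\rho'\|_{L^1}\to0$, then $\rd(X,X')\to0$.
\end{lemma}

\begin{proof}
Fix a small $\e>0$ and put $\theta=1-\e$. Choose $\delta$ so that $\int_{\Omega_\delta}\rho$ and $\int_{\Omega'_\delta}\rho'$ are at least $1-\e$. The set
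$$
\mathcal U=\big\{z\in\Omega_\delta\cap\Omega'_\delta:\ |\rho(z)-\rho'(z)|\le\|\rho-\rho'\|_{L^1}^{1/2}\big\}
$$
satisfies $\int_{\mathcal U}\rho\ge1-2\e-o(1)$, because $\rho$ is bounded. Choose $r_0$ so that for $r\ge r_0$ the upper limit in Theorem \ref{cond}(ii), with $\delta/2$ in place of $\delta$, is less than $\e$ for both ensembles. We also require $\pi\rho\,\theta^2r_0^2\ge1$ on $\Omega_{\delta/2}$.

Take finitely many disjoint disks in the unit square, of total area at least $1-\e$. Dilate this pattern by a constant $\ell$ so that all radii exceed $r_0$. Tile the plane by squares of side $\ell/\sqrt N$, each carrying a rescaled copy of the pattern, and keep the squares which meet $\mathcal U$. This gives $O(N)$ disjoint disks, with centers $z_j$ and radii $r_j/\sqrt N$, where the $r_j$ range over a fixed finite set. By Proposition \ref{dens}(i), for large $N$ the retained squares lie in $\Omega_{\delta/2}\cap\Omega'_{\delta/2}$, and $\rho,\rho'$ vary by $O(N^{-1/2})$ on each. In particular $\max_j|\rho(z_j)-\rho'(z_j)|\to0$.

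Let $\xi_j$ and $\xi_j'$ be the sets of eigenvalues of $X$ and $X'$ within distance $\theta r_j/\sqrt N$ of $z_j$. Put $m_j=\pi\rho(z_j)\theta^2r_j^2\ge1$. Theorem \ref{cond}(i) gives, uniformly in $j$,
$$
\E|\xi_j|=m_j+o(1),\qquad\E|\xi_j|^2\le m_j^2+m_j+o(1)\le3m_j^2.
$$
Comparison of a Riemann sum with its integral gives
$$
(1-5\e-o(1))N\le\sum_jm_j\le(1+o(1))N.
$$

The sets $\xi_1,\dots,\xi_{j-1}$ are determined by the eigenvalues outside the $j$-th disk. By Theorem \ref{cond}(ii) and convexity, the conditional law of $\xi_j$ given these sets is, on average, within $\e$ of the rescaled law of $\Gin_{\pi\rho(z_j)}\cap D_{\theta r_j}$. The same holds for $\xi'_j$, and the two Ginibre laws are at distance $o(1)$.

We now construct the pairs $(\xi_j,\xi'_j)$ one after another, using at each step a maximal coupling of the two conditional laws. Then $\PP(\xi_j\ne\xi'_j)\le3\e$ for large $N$. Finally we sample $X$ given $(\xi_j)$, and $X'$ given $(\xi'_j)$. By the Cauchy--Schwarz inequality,
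\begin{align*}
\E|\sigma(X)\setminus\sigma(X')|&\le N-\sum_j\E|\xi_j|+\sum_j\E\big[|\xi_j|\,\mathbf 1_{\xi_j\ne\xi'_j}\big]\\
&\le(5\e+3\sqrt\e+o(1))N.
\end{align*}
As $\e$ is arbitrary, the lemma follows.
\end{proof}

We turn to Theorem \ref{main}. If $\rd(X,X')\to0$, the expected spectral distributions are at vanishing total variation distance, so $\mu=\mu'$.

Conversely let $\mu=\mu'$, and take $A$ and $A'$ independent. Let $\bar\mu_A$ be the conditional expectation, given $A$, of the spectral distribution of $X$. Then $\bar\mu_A\to\mu$ weakly in probability. By Theorem \ref{cond}(i) with $m=1$ and Proposition \ref{dens}(ii), the total variation distance between $\bar\mu_A$ and $\rho\,\rd^2z$ tends to zero uniformly on $\{\av{A^*A}\le K\}$. By tightness, $\rho\,\rd^2z\to\mu$ weakly in probability, and likewise $\rho'\,\rd^2z\to\mu$.

On a compact subset of $L^1$, weak convergence of measures is equivalent to convergence in norm. Proposition \ref{dens}(iii) and tightness therefore give $\|\rho-\rho'\|_{L^1}\to0$ in probability. By Lemma \ref{glue}, the distance $\rd$ between the conditional laws given $(A,A')$ tends to zero in probability. Since $\rd$ is at most $1$ and is jointly convex in the two laws, $\rd(X,X')\to0$. \qed

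\section{The limit law of Schur blocks}

In Sections 5 and 6 we take $t=1$ and fix an arbitrary sequence of admissible pairs $(A,z)$. It suffices to prove Theorem \ref{cond} along such sequences. The parameters $b$ and $\kappa$ are bounded, so by passing to a subsequence we may assume that they converge. In limit laws the same letters denote their limits. We write $c_N$ for positive constants which depend only on the dimensions involved, and not on $(A,z)$. They may change from line to line.

\subsection{Schur blocks}

Let $\lambda=(\lambda_1,\dots,\lambda_m)$ be an ordered tuple of distinct eigenvalues of $Y$. Apply the Gram--Schmidt procedure to the corresponding eigenvectors, and multiply the resulting vectors by independent uniform phases. We obtain an $N\times m$ isometry $U=(u_1,\dots,u_m)$ with
$$
YU=UB,\qquad B=\Lambda+T,
$$
where $\Lambda=\operatorname{diag}(\lambda)$ and $T$ is strictly upper triangular. For a square matrix or a scalar $B$, put
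$$
\varphi(B)=2\sqrt N\re(\bar a\tr B)+\re(\bar\kappa\tr B^2),\qquad h(B)=-\sqrt Na+bB-\kappa B^*.
$$
With $\Xi=\sqrt NU^*WU$, define
\begin{equation}\label{Z}
Z=h(B)-U^*GU=\Xi-\sqrt Na-(1-b)B-\kappa B^*.
\end{equation}
Fix $L$. Let $\mu_{N,m}$ be the finite measure given by $\int F\,\rd\mu_{N,m}=\E\sum F(\lambda,T,Z)$, the sum being over ordered $m$-tuples of distinct points of $\xi\cap D_L$.

\begin{proposition}\label{block}
Theorem \ref{cond}(i) holds. Moreover $\mu_{N,m}$ converges weakly to
$$
\mathbf 1_{D_L^m}R^b_m(\lambda)\,\rd\lambda\otimes\Law(T_m)\otimes\Law(Z_m).
$$
Here the entries of $T_m$ above the diagonal are independent circular complex Gaussians of variance $1/b$, and $Z_m$ is the centered Gaussian matrix with
\begin{equation}\label{mgf}
\E\,e^{2\re\tr\Theta^*Z_m}=\exp\big((1-b)\|\Theta\|_2^2+\re(\bar\kappa\tr\Theta^2)\big).
\end{equation}
Finally, $\limsup_N\int|Z_{mm}|^4\,\rd\mu_{N,m}<\infty$.
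\end{proposition}

Note that \eqref{mgf} gives
\begin{equation}\label{var}
\E|\tr\Theta^*Z_m|^2=(1-b)\|\Theta\|_2^2\le\|\Theta\|_2^2.
\end{equation}

Let $W_U$ be the compression of $W$ to the orthogonal complement of the range of $U$, and define $Y_U$ likewise. The partial Schur decomposition has Jacobian $|\Delta(\lambda)|^2\prod_j|\det(Y_U-\lambda_j)|^2$, see \cite[Section 4]{MO}. After integration of the two remaining blocks of $Y$, the intensity of $(\lambda,T,U)$ is therefore
\begin{equation}\label{KR}
c_N|\Delta(\lambda)|^2\,e^{-\|\sqrt NWU-UB\|_2^2}\,\mathcal D(U,\lambda)\,\rd\lambda\,\rd T\,\rd U.
\end{equation}
Here $\rd U$ is the invariant probability measure on isometries, and
$$
\mathcal D(U,\lambda)=\E\prod_{j=1}^m|\det(\sqrt NW_U+G'-\lambda_j)|^2,
$$
with $G'$ a standard complex Gaussian matrix of size $N-m$.

\subsection{Two asymptotic formulas}

The matrix $M=\left(\begin{smallmatrix}\eta&W\\-W^*&\eta\end{smallmatrix}\right)$ has inverse $\left(\begin{smallmatrix}\eta\wt H&-WH\\HW^*&\eta H\end{smallmatrix}\right)$, of norm at most $1/\eta$. Jacobi's formula for complementary minors gives
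\begin{equation}\label{jac}
\fd(U):=\frac{\det(\eta^2+W_U^*W_U)}{\det(\eta^2+W^*W)}=\det\begin{pmatrix}\eta U^*\wt HU&-U^*WHU\\U^*HW^*U&\eta U^*HU\end{pmatrix}\le\eta^{-2m}.
\end{equation}
The next two lemmas are proved in Appendix B.

\begin{lemma}\label{ferm}
Let $I_b(\lambda)=\int_{\mathrm U(m)}e^{b\tr V^*\Lambda V\Lambda^*}\rd V$. Uniformly in $U$ and in bounded $\lambda$,
$$
\mathcal D(U,\lambda)=c_N\,e^{-Nm\eta^2}(\det H)^{-m}\alpha^{-m^2/2}e^{-\varphi(\Lambda)}\big(I_b(\lambda)\fd(U)^m+o(1)\big).
$$
\end{lemma}

\begin{lemma}\label{bos}
Let $n=N+O(1)$, and let $H$ be any positive definite $n\times n$ matrix with $\|H\|=O(1)$ and $\tr H=N+O(1)$. Put $\alpha=N^{-1}\tr H^2$. Let $\cK$ be a Hermitian operator on $\C^{n\times m}$, with inner product $(x,y)=\tr x^*y$, such that $\wt\cK=H^{1/2}\cK H^{1/2}$ has norm $O(1)$. Then, uniformly,
\begin{multline*}
\int e^{-N\tr U^*H^{-1}U+\sqrt N(U,\cK U)}\,\rd U\\
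=c_N(\det H)^m\alpha^{-m^2/2}\exp\Big(\frac{\tr\wt\cK}{\sqrt N}+\frac{\tr\wt\cK^2}{2N}-\frac{\tr v^2}{2\alpha}+o(1)\Big).
\end{multline*}
The Hermitian $m\times m$ matrix $v$ is defined by $\tr vP=N^{-1}\tr\wt\cK\mathcal P$ for all Hermitian $P$, where $\mathcal Px=HxP$.
\end{lemma}

We also use the Harish-Chandra--Itzykson--Zuber formula in the form
\begin{equation}\label{hciz}
b^{m(m+1)/2}\,|\Delta(\lambda)|^2I_b(\lambda)\,e^{-b\|\Lambda\|_2^2}=C_mR^b_m(\lambda),
\end{equation}
where $C_m>0$ depends only on $m$.

\subsection{Proof of Proposition \ref{block}}

{\it Step 1: bounded $T$.} For any $m\times m$ matrix $B$,
$$
-\|\sqrt NWU-UB\|_2^2=Nm\eta^2-\|B\|_2^2-N\tr U^*H^{-1}U+2\re\tr B^*\Xi.
$$
Apply Lemma \ref{bos} to $\cK x=WxB^*+W^*xB$. Since $WHW^*=1-\eta^2\wt H$, we have
$$
\frac{\tr\wt\cK}N=2\re(\bar a\tr B),\qquad\frac{\tr\wt\cK^2}{2N}=\re(\bar\omega\tr B^2)+(1-\eta^2\beta)\|B\|_2^2,
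$$
and $v=\gamma B^*+\bar\gamma B$. Hence, locally uniformly in $B$,
\begin{equation}\label{J}
\begin{split}
J(B)&:=\int e^{-N\tr U^*H^{-1}U+2\re\tr B^*\Xi}\,\rd U\\
&\phantom{:}=c_N(\det H)^m\alpha^{-m^2/2}e^{\varphi(B)+(1-b)\|B\|_2^2+o(1)}.
\end{split}
\end{equation}
Let $\nu_B$ be the probability measure on isometries proportional to this integrand. Under $\nu_B$ the Laplace transform of $\Xi$ is $J(B+\Theta)/J(B)$. By \eqref{Z} and \eqref{J}, that of $Z$ tends to \eqref{mgf}. So $Z$ converges in law to $Z_m$.

Next add to $\cK$ the operator $x\mapsto RxP$, where $R$ and $P$ are Hermitian of bounded norm. Lemma \ref{bos} shows that
\begin{equation}\label{conc}
\E_{\nu_B}\exp\big(\sqrt N\tr[(U^*RU-\av{HR})P]\big)\le C.
\end{equation}
Take for $R$ the matrices $H$, $\wt H$ and the real and imaginary parts of $WH$. By \eqref{jac}, $\fd(U)-(\alpha b)^m\to0$ in probability, because $\eta^2\alpha\beta+|\gamma|^2=\alpha b$.

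Now let $B=\Lambda+T$, so that $\varphi(B)=\varphi(\Lambda)$. Multiply \eqref{KR} by a bounded continuous function $F(Z)$ and integrate over $U$. By \eqref{J} and Lemma \ref{ferm} the result is, locally uniformly in $(\lambda,T)$,
$$
c_N\big(b^{m^2}|\Delta(\lambda)|^2I_b(\lambda)e^{-b\|B\|_2^2}\,\E F(Z_m)+o(1)\big).
$$
By \eqref{hciz} this equals $c_N(R^b_m(\lambda)g_b(T)\,\E F(Z_m)+o(1))$, where $g_b$ is the density of $T_m$. To find the last constant, take $A=0$, $z=0$ and $F=1$. Then $b=1$, the matrix $T$ is standard Gaussian and independent of $\lambda$ by \eqref{KR}, and the correlation functions converge to $R^1_m$ by Ginibre's formula. Hence this $c_N$ tends to $1$.

\medskip\noindent
{\it Step 2: the total mass.} Let $U_j=(u_1,\dots,u_j)$ and $W_j=W_{U_j}$, with $W_0=W$ and $\fd(U_0)=1$. Integration over $T$ replaces the exponential in \eqref{KR} by a constant times
$$
\prod_{j=1}^me^{-\|(\sqrt NW_{j-1}-\lambda_j)u_j\|^2}.
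$$
Under $\rd U$, each $u_j$ is uniform on the unit sphere orthogonal to its predecessors.

Replacing $W$ by $W_{j-1}$, with $\eta$ unchanged, alters $M^{-1}$ by a matrix of rank at most $2m$ and of bounded norm, once we pad with zeros. Thus $\av H,a,\alpha,\beta,\gamma,\omega$ change by $O(1/N)$. The computation \eqref{J} with $m=1$ therefore gives, uniformly in $U_{j-1}$,
\begin{equation}\label{step}
\int e^{-\|(\sqrt NW_{j-1}-\lambda_j)u_j\|^2}\rd u_j=c_N\frac{e^{N\eta^2}\det H}{\alpha^{1/2}\,\fd(U_{j-1})}\,e^{\varphi(\lambda_j)-b|\lambda_j|^2+o(1)}.
\end{equation}
Let $\nu'$ be the law of $U$ when $u_1,\dots,u_m$ are drawn successively with densities proportional to these integrands.

As in Step 1, under $\nu'$ each $Z_{jj}$ has bounded exponential moments. Put $\fd_j=\fd(U_j)/\fd(U_{j-1})$. Formulas \eqref{jac} and \eqref{conc}, applied to $W_{j-1}$, give $\nu'(|\fd_j-\alpha b|>\e)\le Ce^{-c_\e\sqrt N}$. Since $\|W\|^2\le CN$, formula \eqref{jac} also gives $cN^{-2}\le\fd_j\le\delta^{-2}$. Hence $(\fd_j/\alpha b)^{\pm1}\to1$ in every $L^p(\nu')$.

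Multiply the $m$ factors \eqref{step} and use Lemma \ref{ferm}. The $m$-point correlation function of $\xi$ is, uniformly on compact sets,
$$
c_N\Big(\alpha^{-m(m+1)/2}(\alpha b)^{m^2-m(m-1)/2}|\Delta(\lambda)|^2I_b(\lambda)e^{-b\|\Lambda\|_2^2}+o(1)\Big).
$$
By \eqref{hciz} this is $c_N(R^b_m(\lambda)+o(1))$, and again $c_N\to1$ by the case $A=0$, $z=0$. This proves Theorem \ref{cond}(i). The same computation with the factor $|Z_{mm}|^4$ inserted proves the moment bound. The total mass of $\mu_{N,m}$ converges to that of the claimed limit, so no mass escapes to large $T$. Weak convergence now follows from Step 1. \qed

\medskip
We shall apply the proposition to the block formed by \emph{all} eigenvalues in $D_L$.

\begin{corollary}\label{jan}
Let $F$ be bounded, and continuous almost everywhere for the limit measure of Proposition \ref{block}. With sums over the $m!$ orderings of the points in $D_L$,
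$$
\E\Big[\mathbf 1_{|\xi\cap D_L|=m}\sum F(\lambda,T,Z)\Big]\to\E\Big[\mathbf 1_{|\Gin_b\cap D_L|=m}\sum F(\lambda,T_m,Z_m)\Big],
$$
where $\Gin_b$, $T_m$ and $Z_m$ are independent.
\end{corollary}

\begin{proof}
We may assume $F\ge0$. When a tuple is extended, its matrices $T$ and $Z$ are the upper left corners of the new ones. The laws of $T_m$ and $Z_m$ are consistent in the same sense. Regard $F$ as a function of these corners. By inclusion-exclusion the left side is $\sum_k\frac{(-1)^k}{k!}\int F\,\rd\mu_{N,m+k}$, and the partial sums are alternately upper and lower bounds. The $k$-th term converges to the corresponding term for the right side, whose modulus is at most $\|F\|_\infty(bL^2)^{m+k}/k!$.
\end{proof}

\section{Proof of the conditional local law}

\subsection{The force on an eigenvalue}

The full Schur decomposition gives, for any test function $F$,
\begin{equation}\label{schur}
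\E\sum_{\lambda}F(Y,\lambda)=c_N\int F(Y,\lambda)\,|\Delta(\lambda)|^2e^{-\|Y-\sqrt NW\|_2^2}\,\rd\lambda\,\rd T\,\rd U.
\end{equation}
On the left $\lambda$ runs over the $N!$ orderings of $\xi$. On the right $U\in\mathrm U(N)$ and $Y=U(\Lambda+T)U^*$. So the joint density of $\xi$ is proportional to $|\Delta|^2w$, where
$$
w(\lambda)=\int e^{-\|U(\Lambda+T)U^*-\sqrt NW\|_2^2}\,\rd T\,\rd U.
$$
This function is positive and smooth, and it is symmetric by \eqref{schur}. For $\zeta\in\xi$, let $f(\zeta)$ be the value at $\xi$ of $-\bar\partial\log w$, the derivative being taken in the coordinate $\zeta$. It depends on the entire spectrum. The key estimate says that this dependence is negligible.

\begin{proposition}\label{force}
For fixed $r\ge1$, let $\mathcal E_r=\sum_{\zeta\in\xi\cap D_r}|f(\zeta)-h(\zeta)|^2$. Then $\E\,\mathcal E_r\to0$.
\end{proposition}

\begin{proof}
{\it Step 1: many formulas for $f$.} Let $\zeta\in\xi$ and $S\subset\xi\setminus\{\zeta\}$. Denote by $u(\zeta,S)$ a unit vector which lies in the span of the eigenvectors of $S\cup\{\zeta\}$ and is orthogonal to those of $S$. It is the Schur vector of $\zeta$ in any ordering in which $S$ is the set of predecessors of $\zeta$.

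The derivative of $\|U(\Lambda+T)U^*-\sqrt NW\|_2^2$ in $\bar\lambda_k$ is $u_k^*Gu_k$. Hence \eqref{schur} gives
$$
\E\sum_\lambda g(\lambda)\,u_k^*Gu_k=\E\sum_\lambda g(\lambda)f(\lambda_k)
$$
for every bounded measurable $g$ of compact support. We may choose $g$ to select one ordering of each configuration. Therefore, for any choice of $\zeta$ and $S$ measurable with respect to $\xi$,
\begin{equation}\label{id}
h(\zeta)-f(\zeta)=\E[Z(\zeta,S)\mid\xi],\qquad Z(\zeta,S):=h(\zeta)-u(\zeta,S)^*Gu(\zeta,S).
\end{equation}

Fix an integer $k$ and radii $r=L_0<L_1<\dots<L_k=L$, to be chosen below. Put $S_j=\xi\cap(D_{L_j}\setminus D_r)$. Let $U,B,Z$ belong to any ordering of $\xi\cap D_L$. For $\zeta\in\xi\cap D_r$ we have $u(\zeta,S_j)=Uy_j$, where the unit vector $y_j$ is determined, up to a phase, by $B$ and $\zeta$. Since $y_j^*By_j=\zeta$, we have $y_j^*h(B)y_j=h(\zeta)$, and so $Z(\zeta,S_j)=y_j^*Zy_j$. Averaging \eqref{id} over $j$ gives
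\begin{equation}\label{avg}
|f(\zeta)-h(\zeta)|^2\le\E\big[|\tr Q_\zeta Z|^2\mid\xi\big],\qquad Q_\zeta=\frac1k\sum_{j=1}^ky_jy_j^*.
\end{equation}

\noindent{\it Step 2: passage to the limit.} For each $\zeta$ we use the following ordering. First comes $\lambda_1=\zeta$, then $S_k$ by increasing modulus, and then the other points of $D_r$ by increasing modulus. In this ordering $Q_\zeta$ is an almost everywhere continuous function of $(\lambda,T)$.

Fix $m_0$. On the event $|\xi\cap D_L|\le m_0$, each $Z(\zeta,S_j)$ is the last diagonal entry of the matrix $Z$ of some tuple of length at most $m_0$. The fourth moment bound of Proposition \ref{block} thus gives uniform integrability, and Corollary \ref{jan} applies to $|\tr Q_\zeta Z|^2$. In the limit $Z_m$ is independent of $Q_\zeta$. By \eqref{avg} and \eqref{var},
$$
\limsup_N\E\big[\mathbf 1_{|\xi\cap D_L|\le m_0}\,\mathcal E_r\big]\le\E\sum_{\zeta\in\Gin_b\cap D_r}\|Q_\zeta\|_2^2,
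$$
where on the right $Q_\zeta$ is built from $\Gin_b\cap D_L$ and $T_m$.

On the complementary event we use \eqref{id} with $S=\emptyset$. By the Cauchy--Schwarz inequality its contribution is at most
$$
\Big(\E\sum_{\zeta\in\xi\cap D_r}|Z(\zeta,\emptyset)|^4\Big)^{1/2}\Big(\frac{\E|\xi\cap D_L|^2}{m_0}\Big)^{1/2}\le\frac{C_L}{\sqrt{m_0}}.
$$
Letting $m_0\to\infty$, we obtain
\begin{equation}\label{red}
\limsup_N\E\,\mathcal E_r\le\E\sum_{\zeta\in\Gin_b\cap D_r}\|Q_\zeta\|_2^2.
\end{equation}

\noindent{\it Step 3: the vectors $y_j$ are almost orthogonal.} We now work in the limit model and condition on $\lambda$. The left eigenvector $x$ of $B=\Lambda+T$ for $\lambda_1$ is given by
$$
x_1=1,\qquad x_l=\frac1{\lambda_1-\lambda_l}\sum_{i<l}x_iT_{il}.
$$
Its truncation $x^{(l)}=(x_1,\dots,x_l,0,\dots,0)$ annihilates the eigenvectors of $\lambda_2,\dots,\lambda_l$. Put $s_l=\|x^{(l)}\|^2$ and $l_j=1+|S_j|$. It follows that $y_j=(x^{(l_j)})^*/\sqrt{s_{l_j}}$, and that
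$$
|y_i^*y_j|^2=s_{l_i}/s_{l_j}\qquad(i<j).
$$
The columns of $T$ are independent Gaussian vectors, so
$$
\frac{s_l}{s_{l-1}}=1+\frac{|g_l|^2}{b|\lambda_1-\lambda_l|^2}
$$
with independent standard complex Gaussians $g_l$. For $2\le l\le l_k$ we have $b|\lambda_1-\lambda_l|^2\le4|\lambda_l|^2$ and $|\lambda_l|\ge1$. Hence, with an absolute constant $c>0$,
$$
\E\big[|y_i^*y_j|^2\mid\lambda\big]\le\tau_j:=\exp\Big(-c\sum_{\zeta'\in S_j\setminus S_{j-1}}|\zeta'|^{-2}\Big)\qquad(i<j).
$$

The number of points of $\Gin_b$ in $\{2^n\le|\zeta'|<2^{n+1}\}$ has mean $3b\,4^n$, and its variance is at most its mean. By the Borel--Cantelli lemma, $\sum|\zeta'|^{-2}$ over the points outside any disk diverges almost surely. By dominated convergence we can choose $L_1,\dots,L_k$ successively so that $\E[|\Gin_b\cap D_r|\,\tau_j]\le r^2/k$ for every $j$. Since $\|Q_\zeta\|_2^2=k^{-2}\sum_{i,j}|y_i^*y_j|^2$, the right side of \eqref{red} is at most $2r^2/k$. As $k$ is arbitrary, the proof is complete.
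\end{proof}

\subsection{Proof of Theorem \ref{cond}(ii)}

Let $\mathcal H=L^2(D_r,e^{-b|\zeta|^2}\rd^2\zeta)$. An antisymmetric unit vector $\psi\in\mathcal H^{\otimes n}$ defines a point process $\xi_\psi$, whose $n$ points have density $|\psi|^2$ with respect to the weighted measure. For two such vectors,
\begin{equation}\label{fid}
\|\Law(\xi_\psi)-\Law(\xi_{\psi'})\|_\TV^2\le1-|(\psi,\psi')|^2.
\end{equation}
The following deterministic lemma is proved in Appendix C. It says that a holomorphic state of full density has only one possible law in the interior.

\begin{lemma}\label{pauli}
Fix $0<\theta<\theta_1<1$ and $b_0>0$. There are laws $\pi_{r,b}$ and a function $\e(r)$, tending to $0$ as $r\to\infty$, with the following property. For all $b\ge b_0$, all large $r$, all $n\ge0$ and every holomorphic antisymmetric unit vector $\psi\in\mathcal H^{\otimes n}$,
$$
\|\Law(\xi_\psi\cap D_{\theta r})-\pi_{r,b}\|_\TV^2\le4\big(b\theta_1^2r^2-\E|\xi_\psi\cap D_{\theta_1r}|\big)+\e(r).
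$$
\end{lemma}

Condition on $\xi\setminus D_r$. This fixes $n=|\xi\cap D_r|$. As a function of the $n$ interior points, write
$$
w=\exp\Big(\sum_{i\le n}\big(\varphi(\lambda_i)-b|\lambda_i|^2\big)+2g\Big),
$$
with $g$ real, smooth and symmetric. Since $h(\zeta)=\bar\partial(b|\zeta|^2-\varphi(\zeta))$, we have $2\bar\partial_ig=h(\lambda_i)-f(\lambda_i)$. The conditional law of $\xi\cap D_r$ is that of $\xi_\psi$, where $\psi$ is the unit vector proportional to
$$
e^g\,\Delta(\lambda_1,\dots,\lambda_n)\prod_{i\le n}\Big(e^{\sqrt N\bar a\lambda_i+\bar\kappa\lambda_i^2/2}\prod_{\zeta\in\xi\setminus D_r}(\lambda_i-\zeta)\Big).
$$
Every factor except $e^g$ is holomorphic, so $\bar\partial_i\psi=\psi\,\bar\partial_ig$.

Let $\Pi$ be the orthogonal projection of $\mathcal H$ onto its holomorphic elements. H\"ormander's estimate \cite{Hor} states that $\|u-\Pi u\|^2\le b^{-1}\|\bar\partial u\|^2$ in $\mathcal H$. Let $\Pi_i$ act on the $i$-th variable. Since $1-\Pi^{\otimes n}\le\sum_i(1-\Pi_i)$, we get
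$$
\|\psi-\Pi^{\otimes n}\psi\|^2\le\tau^2:=\frac1{4b}\,\E[\mathcal E_r\mid\xi\setminus D_r].
$$
By \eqref{fid} there is a holomorphic antisymmetric unit vector $\psi_0$ such that the laws of $\xi_\psi$ and $\xi_{\psi_0}$ are within $\tau$. (Normalize the projection. If it vanishes, then $\tau\ge1$ and any choice will do.) Their mean numbers of points in $D_{\theta_1r}$ differ by at most $n\tau$.

Apply Lemma \ref{pauli} to $\psi_0$, and average over $\xi\setminus D_r$ using Jensen's inequality. This gives
\begin{multline*}
\E\,\big\|\Law(\xi\cap D_{\theta r}\mid\xi\setminus D_r)-\pi_{r,b}\big\|_\TV\\
\le\E\tau+\Big(4\big(b\theta_1^2r^2-\E|\xi\cap D_{\theta_1r}|+\E[n\tau]\big)+\e(r)\Big)^{1/2}.
\end{multline*}
Proposition \ref{force} gives $\E\tau^2\to0$. Theorem \ref{cond}(i) gives $\E n^2=O(1)$ and $\E|\xi\cap D_{\theta_1r}|=b\theta_1^2r^2+o(1)$. So the right side is at most $\sqrt{\e(r)}+o(1)$.

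By convexity, the unconditional law of $\xi\cap D_{\theta r}$ is within the same distance of $\pi_{r,b}$. By \eqref{tv}, so is the law of $\Gin_b\cap D_{\theta r}$. The upper limit in Theorem \ref{cond}(ii) is therefore at most $2\sqrt{\e(r)}$. \qed

\appendix

\section{Proof of the properties of $\rho$}

We prove Proposition \ref{dens}.

(i) The function $\av{H_s}$ is smooth in $(z,s)$ and strictly decreasing in $s$. So $\eta$ is continuous, and smooth on $\Omega_0$. Differentiating $\av H=1$ gives $\partial\eta^2=\bar\gamma/\alpha$. We have $\alpha\ge\av H^2=1$, and by the Cauchy--Schwarz inequality
$$
|\gamma|^2\le\alpha\av{HWHW^*}=\alpha(1-\eta^2\beta).
$$
This proves both $b\le1$ and $|\nabla\eta^2|\le2$.

At most $4KN/|z|^2$ singular values of $W$ are smaller than $|z|/2$. On $\Omega_\delta$ this gives $1=\av H\le(4K\delta^{-2}+4)/|z|^2$. Thus $z$ and $\av{W^*W}$ are bounded. Consequently $H\ge cP$ and $\wt H\ge c\wt P$ for orthogonal projections $P,\wt P$ of rank at least $3N/4$. Since $\av{P\wt P}\ge1/2$, we get $b\ge\delta^2c^2/2$. The upper bounds on $\alpha$ and $|\nabla b|$ follow because $H$, $\wt H$ and $WH$ are bounded on $\Omega_\delta$.

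(ii) For $0<s\le1$ let $L_s(z)=\av{\log(W^*W+s^2)}$. Then
$$
\bar\partial L_s=-\av{WH_s},\qquad\partial\bar\partial L_s=s^2\av{H_s\wt H_s}=:\pi\rho_s.
$$
At infinity $L_s-\log|z|^2\to0$ and $\rho_s=O(|z|^{-4})$. Hence $\rho_s$ is a probability density and $L_s(z)=\int\log|z-z'|^2\rho_s(z')\,\rd^2z'$. By concavity, the average of $L_s$ over $|z|=R$ is at most $\log(R^2+K+1)$. This average equals $\int\log\max(R^2,|z'|^2)\rho_s(z')\,\rd^2z'$, so
$$
\int_{|z|>2R}\rho_s\le(K+1)/R^2.
$$

The function $\av{WH_s}-\av{WH_{\max(\eta,s)}}$ is Lipschitz and vanishes outside the bounded set $\Omega_s$. Its $\partial$-derivative is $b-\pi\rho_s$ on $\Omega_s$, and zero almost everywhere else. Integration gives $\int_{\Omega_s}\rho=\int_{\Omega_s}\rho_s$. Therefore
$$
m(s):=1-\int_{\Omega_s}\rho=\int_{\{\eta\le s\}}\rho_s\ge0,
$$
and $m$ is nondecreasing. We have $\av{H_s\wt H_s}\le\av{H_s^2}$ and $\int_{\eta(z)}^\infty s\av{H_s^2}\,\rd s\le1/2$. It follows that
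$$
m(\delta)\log\frac1\delta\le\int_\delta^1m(s)\frac{\rd s}s\le\frac{K+1}{R^2}\log\frac1\delta+2R^2.
$$
Take $R^4=\log(1/\delta)$.

(iii) Let $\chi$ be a Lipschitz cutoff equal to $0$ on $[0,2\delta^2]$ and to $1$ on $[4\delta^2,1]$. By (i), the functions $\chi(\eta^2)\rho_A$ are uniformly bounded, uniformly Lipschitz, and supported in a fixed disk. By (ii), they approximate $\rho_A$ in $L^1$ uniformly as $\delta\to0$. The Arzel\`a--Ascoli theorem concludes the proof. \qed

\section{Asymptotics of two matrix integrals}

\begin{proof}[Proof of Lemma \ref{ferm}]
For $q\in\C^{m\times m}$ let
$$
M(q)=M_0(q)-N^{-1/2}E,\qquad M_0(q)=\begin{pmatrix}q&W\\-W^*&q^*\end{pmatrix},\qquad E=\begin{pmatrix}0&\Lambda\\-\Lambda^*&0\end{pmatrix}.
$$
The blocks act on $\C^m\otimes\C^N$, with $q,\Lambda$ acting on the first factor and $W$ on the second. Define $M_U(q)$ in the same way from $W_U$. The duality formula for characteristic polynomials of deformed Ginibre matrices (see \cite{Gre,LZ}) reads
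$$
\mathcal D(U,\lambda)=c_N\int_{\C^{m\times m}}e^{-N\|q\|_2^2}\det M_U(q)\,\rd q.
$$
Let $x_1,\dots,x_m$ be the eigenvalues of $q^*q$, and let $\Phi(x)=\av{\log(x+W^*W)}-x$. Then
$$
e^{-N\|q\|_2^2}\det M_0(q)=e^{N\sum_j\Phi(x_j)}.
$$
We have $\Phi'(\eta^2)=0$, $\Phi''(\eta^2)=-\alpha$ and $\Phi''(x)\le-(x+C)^{-2}$. Therefore
\begin{equation}\label{concave}
\Phi(x)\le\Phi(\eta^2)-c\min(|x-\eta^2|^2,|x-\eta^2|)\qquad(x>0).
\end{equation}

Consider first the region $\|q^*q-\eta^2\|>\delta^2/2$. Let $\epsilon=C/\sqrt N$, with $C\ge\max(1,\|\Lambda\|)$. The perturbation by $E$ increases each singular value $\sigma$ by at most $\epsilon$, and $(\sigma+\epsilon)^2\le(1+\epsilon)(\sigma^2+\epsilon)$. Using also \eqref{jac} with $x_j+\epsilon$ in place of $\eta^2$, we bound the integrand by $\exp(C\sqrt N+N\sum_j\Phi(x_j+\epsilon))$. By \eqref{concave}, this region contributes $O(e^{Nm\Phi(\eta^2)-cN})$.

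In the remaining region write $q=V(\eta^2+N^{-1/2}S)^{1/2}$, with $V$ unitary and $S$ Hermitian. Then $\rd q=c_N\,\rd V\,\rd S$. The matrix $M(q)^{-1}$ is bounded, and differs from $M_0(\eta V)^{-1}$ by $O((1+\|S\|)/\sqrt N)$. By Jacobi's formula, $\det M_U(q)/\det M(q)$ is a minor of $M(q)^{-1}$ of size $2m^2$. So it equals $\fd(U)^m+O((1+\|S\|)/\sqrt N)$, uniformly in $U$.

We expand $\log\det(1-N^{-1/2}M_0^{-1}E)$, using
$$
M_0^{-1}=\begin{pmatrix}q^*(qq^*+WW^*)^{-1}&-W(q^*q+W^*W)^{-1}\\W^*(qq^*+WW^*)^{-1}&q(q^*q+W^*W)^{-1}\end{pmatrix}.
$$
Up to errors $O((1+\|S\|^2)/\sqrt N)$, which also absorb the higher orders, the first two terms are
\begin{align*}
-N^{-1/2}\tr M_0^{-1}E&=-2\sqrt N\re(\bar a\tr\Lambda)+\tr S(\gamma\Lambda^*+\bar\gamma V^*\Lambda V),\\
-(2N)^{-1}\tr(M_0^{-1}E)^2&=-\re(\bar\omega\tr\Lambda^2)+\eta^2\beta\tr V^*\Lambda V\Lambda^*.
\end{align*}
For bounded $S$ we also have $N\sum_j\Phi(x_j)=Nm\Phi(\eta^2)-\frac\alpha2\tr S^2+o(1)$.

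Since $\|S\|\le\sqrt N$ in this region, \eqref{concave} shows that the integrand, divided by $e^{Nm\Phi(\eta^2)-2\sqrt N\re(\bar a\tr\Lambda)}$, is at most $Ce^{C\|S\|-c\|S\|^2}$. We may thus pass to the Gaussian integral over $S$. It equals a constant times
$$
\alpha^{-m^2/2}\exp\Big(\frac{\re(\bar\gamma^2\tr\Lambda^2)+|\gamma|^2\tr V^*\Lambda V\Lambda^*}{\alpha}\Big).
$$
Collecting terms, and using $e^{N\Phi(\eta^2)}=e^{-N\eta^2}/\det H$, we obtain the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{bos}]
Push the measure $e^{-N\tr x^*H^{-1}x+\sqrt N(x,\cK x)}\rd x$ on $\C^{n\times m}$ forward by $x\mapsto x^*x$. By the polar decomposition, the resulting density is continuous at the identity, and its value there is $c_N$ times the integral we want. By Fourier inversion that integral equals
$$
c_N(\det H)^m\int e^{-\mathrm i\sqrt N\tr P}\det\big(1-N^{-1/2}(\wt\cK+\mathrm i\mathcal P)\big)^{-1}\rd P,
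$$
where $P$ runs over Hermitian $m\times m$ matrices. We have $\tr\mathcal P=\tr H\tr P$ and $\tr\mathcal P^2=N\alpha\tr P^2$. For bounded $P$ the integrand is therefore
$$
\exp\Big(\frac{\tr\wt\cK}{\sqrt N}+\frac{\tr\wt\cK^2}{2N}+\mathrm i\tr vP-\frac\alpha2\tr P^2+O(N^{-1/2})\Big).
$$
At least $cN$ eigenvalues of $H$ exceed $1/2$, and $1/2\le1-N^{-1/2}\wt\cK\le2$ for large $N$. Hence
$$
\big|\det\big(1-N^{-1/2}(\wt\cK+\mathrm i\mathcal P)\big)\big|\ge\det(1-N^{-1/2}\wt\cK)\Big(1+\frac{\|P\|^2}{16N}\Big)^{cN/2}.
$$
This justifies both the inversion and dominated convergence. The Gaussian integral over $P$ gives the result.
\end{proof}

\section{Holomorphic states of full density}

We prove Lemma \ref{pauli}. The normalized monomials $e_0,e_1,\dots$ form an orthonormal basis of the holomorphic subspace of $\mathcal H$. Put $x=br^2$. The mass of $|e_j|^2$ in $D_{sr}$ is
$$
p_j(s)=\frac{\PP(\Gamma_{j+1}\le s^2x)}{\PP(\Gamma_{j+1}\le x)},
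$$
where $\Gamma_j$ is a sum of $j$ independent standard exponential variables. Let $s<s'\le1$ and $q=(s/s')^2$. A linear change of variables in the numerator gives $p_j(s)\le q^{j+1}e^{(1-q)s'^2x}$. As $qe^{1-q}<1$, it follows that
\begin{equation}\label{tail}
\sum_{j+1\ge s'^2x}p_j(s)\to0\qquad(x\to\infty).
\end{equation}
Fix $\theta<\theta_2<\theta_1$ and put $k=\lfloor\theta_2^2x\rfloor$. For large $x$, with $o(1)$ referring to $x\to\infty$,
\begin{equation}\label{three}
\min_{j<k}p_j(\theta_1)\ge\frac12,\qquad\sum_{j\ge k}p_j(\theta)=o(1),\qquad\sum_jp_j(\theta_1)\le\theta_1^2x+o(1).
\end{equation}
The first bound is the law of large numbers, and the second is \eqref{tail}. For the third, use \eqref{tail} with $s=\theta_1<s'<1$. In the remaining terms the denominators are at least $1-e^{-cx}$, and the numerators sum to at most $\theta_1^2x$.

Expand $\psi=\sum_{|I|=n}c_Ie_I$ in the Slater determinants $e_I$ of the $e_j$. Let $n_j=\sum_{I\ni j}|c_I|^2\le1$. The monomials are orthogonal on every disk centered at the origin, so
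$$
\E|\xi_\psi\cap D_{\theta_1r}|=\sum_jn_jp_j(\theta_1).
$$
Let $I_0=\{0,\dots,k-1\}$. By \eqref{three},
\begin{equation}\label{holes}
q_0:=\sum_{I\not\supset I_0}|c_I|^2\le2\sum_j(1-n_j)p_j(\theta_1)\le2\big(\theta_1^2x-\E|\xi_\psi\cap D_{\theta_1r}|\big)+o(1).
\end{equation}
If $q_0=1$, the claimed bound is trivial. Otherwise let $\psi_1$ be the normalized sum of the terms with $I\supset I_0$. By \eqref{fid}, the laws of $\xi_\psi$ and $\xi_{\psi_1}$ are within $\sqrt{q_0}$.

For $j\ge k$, replace $e_j$ by its normalized restriction to $D_r\setminus D_{\theta r}$. This turns $\psi_1$ into a vector $\psi_2$. Functions with different indices remain orthogonal, since they have different angular dependence. So $\psi_2$ is a unit vector, and
$$
(\psi_1,\psi_2)\ge\prod_{j\ge k}(1-p_j(\theta))^{1/2}=1-o(1).
$$

It remains to identify $\xi_{\psi_2}\cap D_{\theta r}$. For $\zeta_1,\dots,\zeta_l\in D_{\theta r}$, expand each Slater determinant along these $l$ variables. Only index sets $J\subset I_0$ contribute. The complementary determinants, indexed by $I\setminus J$, are orthonormal for distinct pairs $(I,J)$. The $l$-point correlation function with respect to the weighted measure is therefore
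$$
\sum_{J\subset I_0,\ |J|=l}\big|\det(e_j(\zeta_i))_{i\le l,\,j\in J}\big|^2=\det\Big(\sum_{j<k}e_j(\zeta_i)\overline{e_j(\zeta_{i'})}\Big)_{i,i'\le l}.
$$
This depends neither on $\psi$ nor on $n$. Let $\pi_{r,b}$ be the corresponding law. The squared distance in the lemma is at most $2q_0+o(1)$, and \eqref{holes} completes the proof. \qed

\end{document}
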